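\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{mathptmx}

\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\rmA}{\mathrm{A}}
\newcommand{\rmD}{\mathrm{D}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\rmL}{\mathrm{L}}
\newcommand{\rmT}{\mathrm{T}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\RInd}{RInd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Matrix Steenrod algebras compute the homology of the finite general linear groups}
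\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Quillen~\cite{Quillen} determined the cohomology of the groups~$\GL_n(\bbF_q)$ with field coefficients in every characteristic except the defining one,~$p$. There he showed that it disappears as~$n$ grows, and the unstable groups have resisted description ever since. Much of what is known concerns the boundary of the region where they vanish. Galatius, Kupers, and Randal-Williams~\cite{GKRW} proved that~$\rmH_d(\GL_n(\bbF_2);\bbF_2)=0$ for~$0<d<2n/3-1$. Szymik~\cite{Szymik} showed by a machine computation that~$\rmH^3(\GL_6(\bbF_2);\bbF_2)\not=0$, which settled the last case of a question of Milgram and Priddy~\cite{MP}. Wang~\cite{Wang} proved that the slope~$2/3$ is optimal. She detects periodic families with the subalgebra of the Steenrod algebra generated by~$\mathrm{Sq}^1$ and~$\mathrm{Sq}^2$, by way of Randal-Williams' stability Hopf algebra~\cite{RW}. Further classes are due to Lahtinen and Sprehn~\cite{LS}.

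Here we identify all of these homology groups, in every rank and degree and together with their products. They are Ext groups over a sequence of Hopf algebras that begins with the dual Steenrod algebra.

For~$m\geqslant1$, consider the infinite lower unitriangular matrices~$(\xi_{ab})_{a,b\geqslant0}$ that are periodic up to Frobenius:~$\xi_{a+m,b+m}=\xi_{ab}^q$. They form a group scheme. Its coordinate ring is the \emph{matrix Steenrod algebra}
\[
\rmA[m]=\bbF_q[\,\xi_{ab}\mid 0\leqslant b<m,\ a>b\,],\qquad
\Delta(\xi_{ac})=\sum_{c\leqslant b\leqslant a}\xi_{ab}\otimes\xi_{bc}.
\]
Let~$\epsilon_0,\dots,\epsilon_{m-1}$ be the standard basis of~$\bbZ^m$, put~$\epsilon_{a+m}=q\epsilon_a$, and give~$\xi_{ab}$ the degree~$\epsilon_a-\epsilon_b$. We write~$\Ext^{s,n}_{\rmA[m]}$ for the~$s$--th cohomology of the cobar complex of~$\rmA[m]$ in degree~$(n,\dots,n)$. For~$m=1$ and~$q=2$, we recover Milnor's dual Steenrod algebra~\cite{Milnor}, with~$\xi_i=\xi_{i0}$, and~$\Ext_{\rmA[1]}$ is the~$E_2$--term of the Adams spectral sequence for the sphere. Splitting the residues modulo~$m+m'$ into the first~$m$ and the last~$m'$ gives a subgroup of block matrices, and hence a map~$\rmA[m+m']\to\rmA[m]\otimes\rmA[m']$ of Hopf algebras.

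\begin{theorem}\label{thm:main}
For all~$q$,~$m$,~$n$, and~$d$, there are linear maps
\[
\Phi_m\colon\rmH_d(\GL_n(\bbF_q);{\det}^{-m})\longrightarrow\Ext_{\rmA[m]}^{mn-d,\,n}
\]
with the following properties, where~$c=2(m+q-1)/q$.
\begin{enumerate}
\item[\upshape(a)] For every~$n$, the map~$\Phi_m$ is bijective if~$d<c$ and surjective if~$d<c+1$.
\item[\upshape(b)] Up to sign, it takes the block-sum product to the product in~$\Ext$.
\item[\upshape(c)] Up to sign, the maps~$\Phi_{m+m'}$ and~$\Phi_m\otimes\Phi_{m'}$ take the dual of the cup product to the map induced by~$\rmA[m+m']\to\rmA[m]\otimes\rmA[m']$.
\end{enumerate}
\end{theorem}

The coefficients depend only on~$m$ modulo~$q-1$, and they are trivial if~$q-1$ divides~$m$. Every degree~$d$ is therefore covered by taking~$m$ large. The sum over all residues of~$m$ gives the homology of~$\SL_n(\bbF_q)$. Over~$\bbF_2$, the result reads as follows.

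\begin{corollary}\label{cor:two}
For all~$n$ and all~$d\leqslant m$, we have
\[
\rmH_d(\GL_n(\bbF_2);\bbF_2)\cong\Ext_{\rmA[m]}^{mn-d,\,n},
\]
and these isomorphisms are part of a ring homomorphism that is defined in all degrees.
\end{corollary}

Behind Theorem~\ref{thm:main} there is a duality that holds without any restriction on the degree. Let the algebraic group~$\GL_n$ act on the affine space~$\calX$ of~$n\times n$ matrices by~$g\cdot A=g^{(q)}Ag^{-1}$, where~$g^{(q)}$ arises from~$g$ by raising the entries to the~$q$--th power.

\begin{theorem}\label{thm:duality}
For all~$m,n\geqslant1$ and~$d\in\bbZ$, the group~$\Ext_{\rmA[m]}^{mn-d,\,n}$ is dual to the rational cohomology group~$\rmH^d(\GL_n;{\det}^m\otimes\bbF_q[\calX])$.
\end{theorem}

For~$q=2$, the coefficients are the functions on~$\GL_n$ with a pole of order at most~$m$ along the singular matrices. Allowing all poles gives the cohomology of~$\GL_n(\bbF_2)$. Allowing only simple poles gives exactly the dual of the Adams~$E_2$--term, with the rank as the internal degree and the cohomological degree as the stem.

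The case~$m=1$ already has consequences. The first is a proof without a computer of the theorem in~\cite{Szymik}: the third Milgram--Priddy class lifts because~$h_1^3\not=0$.

\begin{corollary}[Szymik]\label{cor:szymik}
The cube of the generator of~$\rmH_1(\GL_2(\bbF_2);\bbF_2)$ is non-zero in~$\rmH_3(\GL_6(\bbF_2);\bbF_2)$.
\end{corollary}

The second should be compared with the vanishing of~$\rmH_d(\GL_n(\bbF_4);\bbF_2)$ for~$0<d<n$, proved in~\cite{GKRW}. The special linear groups have no vanishing range of that slope.

\begin{corollary}\label{cor:four}
We have~$\rmH_{2i}(\SL_{3i}(\bbF_4);\bbF_2)\not=0$ for all~$i\geqslant1$.
\end{corollary}

Theorem~\ref{thm:main} identifies the groups but does not tabulate their dimensions, which are not known in general even for the Adams~$E_2$--term. We do not decide whether~$\Phi_1$ is surjective in all degrees.

Several ingredients are borrowed. The passage from the finite to the algebraic group follows Bendel, Nakano, and Pillen~\cite{BNP}, with weight estimates in the style of~\cite{CPSK}. The extensions between exterior powers and their Frobenius twists go back to~\cite{FFSS}. Cha{\l}upnik~\cite{Ch2} found dualities between Ext groups of Frobenius twisted functors that conjugate Young diagrams, and Proposition~\ref{prop:duality} below is in that spirit. We also rely on Touz\'e's simplicial description of Ringel duality~\cite{Touze}.

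Section~\ref{sec:strategy} divides the proof into three comparisons, and Section~\ref{sec:computations} carries them out.

\section{The strategy}\label{sec:strategy}

Let~$k=\bbF_q$ with~$q=p^r$. From now on, groups are affine group schemes over~$k$, modules are rational, and~$Y^{(q)}$ is the twist of a module~$Y$ by the~$q$--th power Frobenius. We fix~$m,n\geqslant1$.

Let~$V=k^n$, so that~$\calX=\Hom(V,V^{(q)})$, and put
\[
\rmT^d=\rmH^d(\GL(V);\det(V)^m\otimes k[\calX]).
\]
The identity matrix in~$\calX$ is fixed by~$\GL_n(\bbF_q)$. Evaluation at this point defines a map~$\rho\colon\rmT^d\to\rmH^d(\GL_n(\bbF_q);{\det}^m)$.

\begin{proposition}\label{prop:poles}
The map~$\rho$ is bijective for~$d<c$ and injective for~$d<c+1$.
\end{proposition}

The second step exchanges the roles of~$m$ and~$n$. Let~$U$ be a vector space of large finite dimension, with a subspace~$R$ of codimension~$m$. Let~$P\leqslant\GL(U)$ be the stabilizer of~$R$. It has the character~$\omega=\det(U/R)^n$, and it acts on the affine space~$\calY=\Hom(R,U^{(q)})$. Put
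\[
\rmD^s=\rmH^s(P;\omega\otimes k[\calY]).
\]

\begin{proposition}\label{prop:duality}
There is a class~$\kappa\in\bigoplus_d\rmT^d\otimes\rmD^{mn-d}$ that induces isomorphisms~$(\rmT^d)^*\cong\rmD^{mn-d}$ for all~$d\in\bbZ$, provided that~$\dim U\geqslant m+qmn$.
\end{proposition}

A general element of~$\calY$ identifies~$U/R$, up to twists, with the next quotients in a long filtration of~$U$. The symmetries of this structure are the periodic matrices of the introduction, and this leads to the third step.

\begin{proposition}\label{prop:steenrod}
If~$\dim U$ is large in terms of~$q$,~$m$,~$n$, and~$s$, then we have~$\rmD^s\cong\Ext^{s,n}_{\rmA[m]}$.
\end{proposition}

The last two propositions give Theorem~\ref{thm:duality}. All three together give part~(a) of Theorem~\ref{thm:main}, and the products can be read off from the construction of~$\kappa$.

We will use the following standard results. For a partition~$\lambda$, let~$\lambda'$ be its conjugate, and let~$S_\lambda$ and~$W_\lambda$ be the Schur and Weyl functors of highest weight~$\lambda$, so that~$S_\lambda(Y)^*=W_\lambda(Y^*)$. Weights are compared in the dominance order.

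\begin{enumerate}
\item[(S1)] For~$\lambda$ with at most~$\dim Y$ parts,~$\Ext^*_{\GL(Y)}(W_\lambda(Y),S_\mu(Y))$ is~$k$ in degree zero if~$\lambda=\mu$, and it vanishes otherwise. If~$\Ext^*_{\GL(Y)}(W_\lambda(Y),M)\not=0$, then~$M$ has a weight~$\geqslant\lambda$. Restriction to a parabolic subgroup is an isomorphism in cohomology. See~\cite[II.4]{Jantzen} for these consequences of Kempf's vanishing theorem.

\item[(S2)] The module~$S^e(Y\otimes Z)$ has a filtration with quotients~$S_\lambda(Y)\otimes S_\lambda(Z)$, and~$\Lambda^e(Y\otimes Z)$ has one with quotients~$W_\lambda(Y)\otimes S_{\lambda'}(Z)$, where~$\lambda$ runs through the partitions of~$e$. These are the Cauchy formulas~\cite{ABW}.

\item[(S3)] The polynomial~$\GL(Y)$--modules of degree~$e$ are the modules over a Schur algebra. It has finite global dimension and computes the rational Ext groups~\cite{Donkin}. If~$\dim Y\geqslant e$, evaluation at~$Y$ identifies these modules with the category~$\calP_e$ of strict polynomial functors of degree~$e$. The functors~$S^e(Z\otimes-)$ are injective in~$\calP_e$, and~$\Hom(F,S^e(Z\otimes-))=F(Z^*)^*$. See~\cite{FS}.

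\item[(S4)] Let~$K$ be the simplicial vector space whose normalized chain complex is~$k$ in degree one. For~$F$ in~$\calP_e$, let~$\Sigma F$ be the normalized chain complex of~$F(-\otimes K)$. Then~$\Sigma$ defines a self-equivalence of the bounded derived category of~$\calP_e$, and~$\Sigma S_\lambda\simeq W_{\lambda'}[e]$. See~\cite{Ch1} and~\cite{Touze}.
\end{enumerate}

\section{The computations}\label{sec:computations}

\subsection{The order of the poles}

\begin{proof}[Proof of Proposition~\ref{prop:poles}]
Write~$G=\GL(V)$, and let~$\delta\in k[\calX]$ be the determinant function. It spans a copy of~$\det(V)^{1-q}$. By Lang's theorem, the open set~$\delta\not=0$ in~$\calX$ is the homogeneous space~$G/\GL_n(\bbF_q)$. It is affine, so Shapiro's lemma gives
\[
\rmH^*(G;\det(V)^m\otimes k[\calX][\delta^{-1}])\cong\rmH^*(\GL_n(\bbF_q);{\det}^m),
\]
and~$\rho$ is induced by the inclusion of~$k[\calX]$ into its localization. Filtering by the order of the pole, we see that it suffices to prove
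\[
\rmH^d(G;\det(V)^l\otimes k[\calX]/\delta)=0\qquad\text{for }d<2l/q\text{ and }l\geqslant m+q-1.
\]

Regard~$V$ and~$V^{(q)}$ as independent variables for a moment. By~(S2), both~$k[\calX]$ and~$\delta k[\calX]$ have good filtrations, and hence so does their quotient~\cite[II.4.17]{Jantzen}. A comparison of characters shows that its factors are the modules~$S_\lambda(V)\otimes W_\lambda(V^{(q)})^*$ for the partitions~$\lambda=(\lambda_1,\dots,\lambda_n)$ with~$\lambda_n=0$. Suppose, then, that
\[
\Ext^d_G(W_\lambda(V)^{(q)},M)\not=0,\qquad M=\det(V)^l\otimes S_\lambda(V),
\]
for such a~$\lambda$. Apply the Lyndon--Hochschild--Serre spectral sequence for the Frobenius kernel~$G_r$, and then~(S1). We find a~$t\leqslant d$ such that~$\rmH^t(G_r;M)$ has a weight~$q\nu$ with~$\nu\geqslant\lambda$. In particular, we have~$\nu_n\leqslant\lambda_n=0$.

There is a spectral sequence of torus modules that converges to~$\rmH^*(G_r;M)$ and starts with the tensor product of~$M$ with symmetric and exterior algebras on twists of the coadjoint module~\cite[I.9.14]{Jantzen}. Its generators of degree one are twisted by at most~$q/p$, and those of degree two by at most~$q$. The last coordinate of a root is at least~$-1$, and that of a weight of~$M$ is at least~$l$. Therefore~$0\geqslant q\nu_n\geqslant l-tq/2$, and~$d\geqslant2l/q$.
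\end{proof}

\subsection{Frobenius and exterior powers}

The complex~$(\Sigma S^e)(Y)$ is the part of weight~$e$ in the bar construction of the symmetric algebra on~$Y$. The shuffle product gives a natural quasi-isomorphism~$\Lambda^e(Y)[e]\to(\Sigma S^e)(Y)$. The Frobenius map~$S^e(Y^{(q)})\to S^{qe}(Y)$ therefore induces a morphism
\[
\phi_e\colon\Lambda^e(Y^{(q)})[e]\longrightarrow\Lambda^{qe}(Y)[qe]
\]
in the derived category of~$\GL(Y)$--modules. It is built from maps of commutative differential graded algebras. Thus, for a direct sum~$Y=Y_1\oplus Y_2$, the total map~$\phi=\bigoplus_e\phi_e$ is the graded tensor product of the maps for~$Y_1$ and~$Y_2$.

For vector spaces~$Y$ and~$Z$, the functoriality of~$\Lambda^e(-\otimes U^{(q)})$ and the morphism~$\phi_e$ for~$Y\otimes U$ give a composite
\begin{align*}
\alpha\colon\Gamma^e\Hom(Z,Y^{(q)})
&\longrightarrow\Hom(\Lambda^e(Z\otimes U^{(q)}),\Lambda^e(Y^{(q)}\otimes U^{(q)}))\\
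&\longrightarrow\Hom(\Lambda^e(Z\otimes U^{(q)}),\Lambda^{qe}(Y\otimes U))[(q-1)e]
\end{align*}
in the derived category of modules over~$\GL(Y)\times\GL(Z)\times\GL(U)$. For a partition~$\tau$, we write~$\Lambda^\tau=\Lambda^{\tau_1}\otimes\Lambda^{\tau_2}\otimes\cdots$, and similarly~$S^\tau$.

\begin{lemma}\label{lem:frobenius}
Assume that~$\dim U\geqslant qe$.
\begin{enumerate}
\item[\upshape(a)] The morphism~$\alpha$ induces an isomorphism on~$\rmH^*(\GL(U);-)$.
\item[\upshape(b)] Let~$\mu$ and~$\tau$ be partitions of~$e$ and~$qe$. If~$\Ext^*_{\GL(U)}(W_\mu(U^{(q)}),\Lambda^\tau(U))$ is non-zero, then~$\tau\leqslant q\mu'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~(S3), we can compute in~$\calP_{qe}$. Since~$K^{(q)}=K$, the functor~$\Sigma$ commutes with precomposition by the Frobenius twist. By~(S4), the cohomology of the target of~$\alpha$ is therefore
\[
\Ext^*_{\calP_{qe}}(S^e(Z\otimes(-)^{(q)}),S^{qe}(Y\otimes-)).
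\]
By~(S3), this is~$S^e(Z\otimes Y^{*(q)})^*=\Gamma^e\Hom(Z,Y^{(q)})$, in degree zero. By construction, the map~$\alpha$ sends an element~$\gamma$ to the composite
\[
S^e(Z\otimes(-)^{(q)})\xrightarrow{\ \gamma\ }S^e(Y^{(q)}\otimes(-)^{(q)})\longrightarrow S^{qe}(Y\otimes-)
\]
with the Frobenius map. The isomorphism in~(S3) evaluates this at~$Y^*$ and composes it with evaluation at the identity,~$S^{qe}(Y\otimes Y^*)\to k$. The result is~$\gamma$ again, which proves~(a).

In the same way, the groups in~(b) agree with~$\Ext^*(S_{\mu'}((-)^{(q)}),S^\tau)$ up to a shift. This is dual to the~$\tau$--weight space of the twist of~$S_{\mu'}$, and all weights of that twist are~$\leqslant q\mu'$.
\end{proof}

\subsection{The duality}

\begin{proof}[Proof of Proposition~\ref{prop:duality}]
The scalars in~$\GL(V)$ and in~$P$ act with weight~$mn-(q-1)e$ on the parts of the two coefficient modules that have polynomial degree~$e$. If~$q-1$ does not divide~$mn$, then both~$\rmT^*$ and~$\rmD^*$ vanish, and we put~$\kappa=0$. Otherwise, let~$e=mn/(q-1)$. Then~$\rmT^*$ is the cohomology of
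\[
M=\det(V)^m\otimes S^e(V\otimes V^{(q)*}),
\]
and~$\rmD^*$ is the cohomology of~$\omega\otimes S^e(R\otimes U^{(q)*})$.

\emph{The class.} For a vector space~$X$ of the same dimension as~$U$, put
\[
N(X)=\det(V)^{-m}\otimes\Lambda^{qe}(V\otimes U)\otimes\Lambda^e(V^*\otimes X).
\]
Taking~$Y=Z=V$ above, we get a morphism~$\alpha\colon M^*\to N(U^{(q)*})[mn]$. The subspace~$V\otimes R$ of~$V\otimes U$ has codimension~$mn$. Consequently, there are equivariant surjections
\begin{equation}\label{eq:top}
\Lambda^i(V\otimes U)\longrightarrow\det(V)^m\otimes\omega\otimes\Lambda^{i-mn}(V\otimes R),
\end{equation}
and for~$i=qe$ we have~$i-mn=e$. Contraction of~$V$ with~$V^*$ gives a pairing of~$V\otimes R$ with~$V^*\otimes X$ that takes values in the symmetric algebra on~$R\otimes X$. Its~$e$--th exterior power, combined with~\eqref{eq:top}, gives a map
\[
\beta\colon N(X)\longrightarrow\omega\otimes S^e(R\otimes X)
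\]
of modules over~$\GL(V)\times P\times\GL(X)$. For~$X=U^{(q)*}$, the composite~$\beta\alpha$ is a class in~$\rmH^{mn}(\GL(V)\times P;M\otimes\omega\otimes S^e(R\otimes U^{(q)*}))$. By the K\"unneth theorem, this group is~$\bigoplus_d\rmT^d\otimes\rmD^{mn-d}$, and we define~$\kappa=\beta\alpha$.

Let~$\rmL$ denote the derived coinvariants for~$\GL(V)$, so that~$\rmL C$ is the dual of~$\RHom_{\GL(V)}(C,k)$. The homology of~$\rmL M^*$ is~$(\rmT^*)^*$, and the map defined by~$\kappa$ arises from applying~$\rmH^*(P;-)$ to
\[
\rmL M^*\xrightarrow{\ \rmL\alpha\ }\rmL N(U^{(q)*})[mn]\xrightarrow{\ \rmL\beta\ }\omega\otimes S^e(R\otimes U^{(q)*})[mn].
\]
We show that both arrows induce isomorphisms.

\emph{The first arrow.} Only finitely many~$\GL(V)$--modules occur. They are finite-dimensional, and the scalars act trivially on them. For large~$a$, they therefore become polynomial of degree~$an$ after tensoring with~$\det(V)^a$. Choose a finite resolution~$I$ of~$\det(V)^a$ by finite-dimensional injective modules over the Schur algebra. By~(S3), we can take
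\[
\rmL C=\Hom_{\GL(V)}(C\otimes\det(V)^a,I)^*.
\]
As a functor of~$C$, each term of this complex is a direct summand of a finite sum of copies of the forgetful functor. Thus~$\rmH^*(\GL(U);C)=0$ implies~$\rmH^*(\GL(U);\rmL C)=0$. By Lemma~\ref{lem:frobenius}(a), this applies to the cone of~$\alpha$. By~(S1), we may replace~$\GL(U)$ with~$P$.

\emph{The second arrow.} Both the source and the target of~$\beta$ have good filtrations as~$\GL(X)$--modules. Fix a total order that refines the dominance order. A module with a good filtration then has a canonical filtration, with quotients~$\Hom_{\GL(X)}(W_\mu(X),-)\otimes S_\mu(X)$, and all equivariant maps preserve it~\cite[II.4 and II.A]{Jantzen}. By~(S1) and~(S2), the map~$\beta$ is filtered with quotients~$\beta_\mu\otimes S_\mu(X)$ for the partitions~$\mu$ of~$e$, where
\[
\beta_\mu\colon N_\mu=\det(V)^{-m}\otimes\Lambda^{qe}(V\otimes U)\otimes W_{\mu'}(V^*)\longrightarrow\omega\otimes S_\mu(R).
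\]
Write~$I_\mu=\RInd_P^{\GL(U)}(\omega\otimes S_\mu(R))$, and let~$f_\mu\colon\rmL N_\mu\to I_\mu$ be adjoint to~$\rmL\beta_\mu$. Now put~$X=U^{(q)*}$. By the tensor identity, it remains to show that each~$f_\mu$ induces an isomorphism on~$\Ext^*_{\GL(U)}(W_\mu(U^{(q)}),-)$. There are two cases.

Suppose first that~$\mu_1\leqslant n$, so that~$\nu=(n^m,\mu)$ is a partition. Then we have~$\det(V)^m\otimes S_{\mu'}(V)=S_{\nu'}(V)$, and~(S1) and~(S2) give
\[
\rmL N_\mu=\RHom_{\GL(V)}(\Lambda^{qe}(V\otimes U),S_{\nu'}(V))^*\simeq S_\nu(U).
\]
Kempf's theorem gives~$I_\mu\simeq S_\nu(U)$ as well. The endomorphisms of this module are scalars, so~$f_\mu$ is an isomorphism as soon as~$\beta_\mu\not=0$. Choose bases~$(x_i)$ of~$X$ and~$(r_i)$ of~$R$. The element
\[
\bigotimes_{i=1}^n(x_1\wedge\dots\wedge x_{\mu'_i})\in\Lambda(X)^{\otimes n}=\Lambda(V^*\otimes X)
\]
is a highest weight vector of weight~$\mu$, and so it defines a map out of~$W_\mu(X)$. Its pairing with~$\bigotimes_i(r_1\wedge\dots\wedge r_{\mu'_i})\in\Lambda(V\otimes R)$ is, up to sign, a product of minors of the generic matrix~$(r_a\otimes x_b)$. This is non-zero, and~\eqref{eq:top} is surjective. Hence~$\beta_\mu\not=0$.

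Suppose now that~$\mu_1>n$. Then~$N_\mu=0$, and we have to show that
\[
\Ext^*_{\GL(U)}(W_\mu(U^{(q)}),I_\mu)=0.
\]
The complex~$I_\mu$ computes the cohomology of the line bundle of weight~$\chi=(n^m,\mu)$ on the flag variety. Let~$\sigma$ be the decreasing rearrangement of~$\chi$, and let~$\varrho$ be the half-sum of the positive roots. The decreasing rearrangement of~$\chi+\varrho$ is~$\leqslant\sigma+\varrho$. The strong linkage principle~\cite[II.6.13]{Jantzen} thus shows that all composition factors of the cohomology of~$I_\mu$ have highest weights~$\leqslant\sigma$. The module~$\Lambda^{\nu'}(U)$ has highest weight~$\nu$, with multiplicity one. It follows by induction on the weight that~$I_\mu$ lies in the triangulated category generated by the modules~$\Lambda^{\nu'}(U)$ with~$\nu\leqslant\sigma$.

If the Ext groups in question were non-zero, Lemma~\ref{lem:frobenius}(b) would give such a~$\nu$ with~$\sigma'\leqslant\nu'\leqslant q\mu'$. Put~$y=\mu'_1+\dots+\mu'_n$ and compare the sums of the first~$n$ entries. We get~$mn+y\leqslant qy$, which means~$y\geqslant e$. But~$\mu_1>n$ says that~$y<e$, a contradiction.
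\end{proof}

\subsection{The matrix Steenrod algebras}

\begin{proof}[Proof of Proposition~\ref{prop:steenrod}]
Choose~$j$ with~$q^j-q^{j-1}>mn$, and assume that~$\dim U>jm+s$. Write
\[
U=E_0\oplus\dots\oplus E_{j-1}\oplus U_j,\qquad U_i=E_i\oplus\dots\oplus E_{j-1}\oplus U_j,
\]
with~$E_i=k^m$ and~$R=U_1$. For~$1\leqslant i\leqslant j$, let~$P_i$ be the stabilizer of the flag~$U_1\supset\dots\supset U_i$. Let~$\calY_i\subseteq\calY$ be the scheme of those maps~$\psi$ such that, for all~$1\leqslant a<i$, we have~$\psi(U_{a+1})\subseteq U_a^{(q)}$ and the induced map
\[
U_a/U_{a+1}\longrightarrow(U_{a-1}/U_a)^{(q)}
\]
is invertible. This is an affine open subset of a linear space, and~$P_i$ acts on it. We have~$(P_1,\calY_1)=(P,\calY)$.

\emph{Removing subsets of large codimension.} Let~$i<j$. Every~$\psi$ in~$\calY_i$ induces a map~$U_i\to(U_{i-1}/U_i)^{(q)}$, and the entries of this map are free coordinates on~$\calY_i$. The open subset~$\calY_i^\circ$ on which it is surjective therefore has a complement of codimension
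\[
\dim U_i-m+1\geqslant s+2.
\]
Local cohomology vanishes below the codimension. Hence~$\calY_i$ and~$\calY_i^\circ$ have the same~$P_i$--equivariant coherent cohomology with coefficients in~$\omega$ in degree~$s$. Passing to the kernel defines an equivariant morphism~$\calY_i^\circ\to P_i/P_{i+1}$, and its fibre over~$U_{i+1}$ is~$\calY_{i+1}$. By induction, restriction gives an isomorphism
\[
\rmD^s\cong\rmH^s(P_j;\omega\otimes k[\calY_j]).
\]

\emph{A normal form.} An element~$\psi$ of~$\calY_j$ induces a filtered isomorphism
\[
\bar\psi\colon U_1/U_j\longrightarrow(U_0/U_{j-1})^{(q)}.
\]
Let~$\psi_0$ be the element that is zero on~$U_j$ and the identity~$E_i\to E_{i-1}^{(q)}$ on the other summands. The orbit map~$g\mapsto g^{(q)}\bar\psi_0g^{-1}$, from~$P_j$ to the affine scheme of all filtered isomorphisms, has a section. Indeed, given~$\bar\psi$, let~$g$ be the identity on~$E_0$ and on~$U_j$, and define it on~$E_1,\dots,E_{j-1}$ recursively by~$g=\bar\psi^{-1}g^{(q)}\bar\psi_0$. Shapiro's lemma therefore gives
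\[
\rmH^s(P_j;\omega\otimes k[\calY_j])\cong\rmH^s(Q;\omega\otimes k[\calZ]),
\]
where~$Q$ is the stabilizer of~$\bar\psi_0$ and~$\calZ=\psi_0+\Hom(U_1,U_{j-1}^{(q)})$ is the fibre over it. Explicitly, we have
\[
Q=(J\times\GL(U_j))\ltimes\Hom(U/U_j,U_j).
\]
Here~$J$ is the group of invertible block lower triangular matrices on~$E_0\oplus\dots\oplus E_{j-1}$ whose blocks satisfy~$g_{a+1,b+1}=g_{ab}^{(q)}$. The blocks in the first column are free coordinates on~$J$, with~$g_{00}\in\GL_m$.

\emph{Weights.} The Levi subgroup~$\GL_m\times\GL(U_j)$ of~$Q$ fixes~$\psi_0$. Consider its central cocharacter that acts on~$E_i$ with weight~$q^i$ and on~$U_j$ with weight~$q^j$. The character~$\omega$ has weight~$mn$. The coordinates on~$\calZ$ and on the unipotent radical of~$Q$ are of three kinds.
\begin{itemize}
\item The coordinates on the unipotent radical of~$J$ have the weights~$1-q^i<0$.
\item The coordinates on~$\Hom(U_j,E_{j-1}^{(q)})$ have weight zero.
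\item All other coordinates have weight at most~$q^{j-1}-q^j<-mn$.
\end{itemize}
Form the Hochschild complex of the unipotent radical of~$Q$ with coefficients in~$\omega\otimes k[\calZ]$. Its part of weight zero does not involve coordinates of the third kind. Invariance under the scalars in~$\GL(U_j)$ then excludes those of the second kind. Thus the invariants under the centre of the Levi subgroup agree with those in the Hochschild complex of the unipotent radical of~$J$ with coefficients in~$\omega$. Only these invariants contribute to the cohomology of the Levi subgroup, and~$\GL(U_j)$ has no higher cohomology with trivial coefficients. The Lyndon--Hochschild--Serre spectral sequence now shows that inflation is an isomorphism
\[
\rmH^s(J;\omega)\cong\rmH^s(Q;\omega\otimes k[\calZ]).
\]

Finally, let~$B\leqslant J$ be the subgroup of lower triangular matrices. Then~$J/B$ is the flag variety of~$\GL_m$, so that~$\rmH^s(J;\omega)=\rmH^s(B;\omega)$ by Kempf's theorem. The group~$B$ is the semidirect product of a torus of rank~$m$ with a unipotent group. The coordinate ring of the latter is the sub-Hopf algebra of~$\rmA[m]$ generated by the~$\xi_{ab}$ with~$a<jm$. The torus acts on~$\xi_{ab}$ with weight~$\epsilon_b-\epsilon_a$ and on~$\omega$ with weight~$(n,\dots,n)$. Hence~$\rmH^s(B;\omega)$ is the cohomology of the cobar complex of this sub-Hopf algebra in degree~$(n,\dots,n)$. The sum of the coordinates of the degree is non-negative for every generator of~$\rmA[m]$, and it is at least~$q^j-1>mn$ for those that we have omitted. They make no difference in this degree, and~$\rmH^s(B;\omega)=\Ext^{s,n}_{\rmA[m]}$.
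\end{proof}

The isomorphism just constructed is composed of restrictions and an inflation. It is therefore compatible with products as~$n$ varies. It is also compatible with increasing~$j$, with enlarging~$U_j$, and with direct sums of pairs~$(U,R)$. In each of these cases the groups~$Q$ and the schemes~$\calZ$ are included in one another, compatibly with the projections to the groups~$J$.

\subsection{The products}

We write~$\kappa(V,U)$ for the class of Proposition~\ref{prop:duality}, and regard it as an equivariant cohomology class on~$\calX\times\calY$. Its definition also makes sense for~$R=U$, where~$m=0$ and~$\kappa=1$.

\begin{lemma}\label{lem:products}
If~$V=V_1\oplus V_2$, then~$\kappa(V,U)$ restricts to~$\pm\kappa(V_1,U)\kappa(V_2,U)$ on the block diagonal matrices. The same holds for direct sums of pairs~$(U,R)$. Adding a summand with~$R=U$ introduces no sign.
\end{lemma}

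\begin{proof}
Let~$A$ and~$\psi$ be the tautological maps on~$\calX\times\calY$, and put~$\ell=\det(V)^m\otimes\omega$. In the equivariant derived category of this affine space, consider the composites
\begin{align*}
\theta_i\colon\Lambda^i(V^{(q)}\otimes U^{(q)})[i]
&\xrightarrow{\ \phi_i\ }\Lambda^{qi}(V\otimes U)[qi]
\longrightarrow\ell\otimes\Lambda^{qi-mn}(V\otimes R)[qi]\\
&\xrightarrow{\ A\otimes\psi\ }\ell\otimes\Lambda^{qi-mn}(V^{(q)}\otimes U^{(q)})[qi],
\end{align*}
where the middle map is~\eqref{eq:top}. For~$i=e$, the source and the target involve the same exterior power. The map~$\alpha$ inserts~$A$ and~$\phi_e$, and the map~$\beta$ inserts~\eqref{eq:top} and~$\psi$ and contracts. Hence~$\kappa$ is the trace of~$\theta_e$.

For a direct sum, each of the three maps is the graded tensor product of the maps for the summands. If~$V=V_1\oplus V_2$, with~$\dim V_a=n_a$, then~$\theta_e$ acts on the summand~$\Lambda^{i_1}\otimes\Lambda^{i_2}$ as~$\pm\theta_{i_1}\otimes\theta_{i_2}$ and maps it to~$\Lambda^{qi_1-mn_1}\otimes\Lambda^{qi_2-mn_2}$. Only a summand with~$(q-1)i_a=mn_a$ for both~$a$ contributes to the trace, and the trace of a tensor product is the product of the traces. If there is no such summand, both sides are zero. The argument for~$(U,R)$ is the same. A summand with~$R=U$ contributes only through~$\Lambda^0$, and so without a sign.
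\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:duality}]
Propositions~\ref{prop:duality} and~\ref{prop:steenrod} give isomorphisms
\[
(\rmT^d)^*\cong\rmD^{mn-d}\cong\Ext_{\rmA[m]}^{mn-d,\,n}
\]
for large~$U$, and this is Theorem~\ref{thm:duality}. By Lemma~\ref{lem:products} and the remark preceding this subsection, the composite does not depend on~$j$ or~$\dim U$. We define~$\Phi_m$ by precomposing it with the dual of~$\rho$. For~$n=0$, both sides are~$k$ in degree zero, and we take the identity.

Part~(a) of Theorem~\ref{thm:main} follows from Proposition~\ref{prop:poles}. The map~$\rho$ commutes with restriction to block diagonal matrices and with cup products. Part~(b) therefore follows from Lemma~\ref{lem:products} for~$V$, and part~(c) from the same lemma for~$(U,R)$.
\end{proof}

Corollary~\ref{cor:two} is the case~$q=2$, where~$c=m+1$ and there are no signs.

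\subsection{The first approximation}

For~$m=1$, we have~$c=2$. Thus~$\Phi_1$ is multiplicative, bijective for~$d\leqslant1$, and surjective for~$d=2$.

\begin{proof}[Proof of Corollary~\ref{cor:szymik}]
The generator of~$\rmH_1(\GL_2(\bbF_2);\bbF_2)$ maps to the generator~$h_1=[\xi_1^2]$ of~$\Ext^{1,2}_{\rmA[1]}$. Its cube maps to~$h_1^3=h_0^2h_2$, which is non-zero~\cite{Adams}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:four}]
Let~$q=4$. The primitive element~$\xi_{10}$ of~$\rmA[1]$ has degree~$3$, and it defines a class~$h\in\Ext^{1,3}_{\rmA[1]}$. The quotient Hopf algebra~$\bbF_4[\xi_{10}]/(\xi_{10}^2)$ has polynomial cohomology, generated by the image of~$h$. Hence all powers of~$h$ are non-zero. By surjectivity, we have~$h=\Phi_1(x)$ for some~$x\in\rmH_2(\GL_3(\bbF_4);{\det}^{-1})$. Then~$x^i$ is a non-zero element of~$\rmH_{2i}(\GL_{3i}(\bbF_4);{\det}^{-1})$. By Shapiro's lemma, this group is a direct summand of~$\rmH_{2i}(\SL_{3i}(\bbF_4);\bbF_4)$.
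\end{proof}

\end{document}
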